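\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\fro}[1]{\left\lVert #1\right\rVert_{\mathrm F}}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bfseries #1}}

\title{Parity Learning with Quantum Memory:\\ Space and Security}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In parity learning, a learner makes one pass over random linear equations in an unknown $x\in\F^n$ and has to recover $x$. Raz proved that a classical learner needs $\Omega(n^2)$ bits of memory or $2^{\Omega(n)}$ samples. Liu, Raz and Zhan extended this to learners that also hold up to $cn$ qubits, for a small constant $c$. It remained open whether a learner with more qubits, but far fewer than $n^2$, could succeed with subexponentially many samples.

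We show that it cannot. Our results concern three aspects of the problem:
\begin{itemize}
\item {\bf Space}: for every $\gamma>0$, a learner with $(1/8-\gamma)n^2$ qubits and $2^{\gamma n/2}$ samples finds $x$ with exponentially small probability. The memory bound is optimal up to a factor of $2+O(\gamma)$.
\item {\bf Simulation}: even after exponentially many samples, the state of a learner with $m\le n^2/20$ qubits can be prepared, with exponentially small error, from $\lceil 2m/n\rceil$ classical linear equations about $x$.
\item {\bf Security}: within the same space bound as in the first item, the stream is indistinguishable from random bits. Hence Raz's bounded-storage encryption scheme is unconditionally secure against quadratically many qubits.
\end{itemize}
The proof replaces the memory by a short explicit list of equations and controls what is lost through a crude $\ell_2$ estimate. Its main ingredient is a bound on the number of affine subspaces on which the top eigenvalue of a matrix-valued function jumps.
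\end{abstract}

\section{Introduction}

How many samples a learner needs can depend heavily on how much it is able to remember. The study of this dependence was started by Shamir \cite{Sha14} and by Steinhardt, Valiant and Wager \cite{SVW16}, and its central example is \emph{parity learning}. A secret $x\in\F^n$ is chosen uniformly. The learner sees a stream of pairs $(a,\ip{a}{x})$, with independent uniform $a\in\F^n$, and must output $x$. Gaussian elimination does this with $O(n)$ samples and $O(n^2)$ bits. Trying all candidates does it with $O(n)$ bits and exponentially many samples. Raz \cite{Raz16} proved that every classical learner needs either quadratic memory or exponentially many samples.

Now let the samples remain classical, but let the memory be quantum. There is no general reason for a classical space bound to survive this change. Quantum memory can be exponentially more compact than classical memory for streaming problems \cite{LeG06,GKKRW07}, including problems whose input is a stream of random classical samples \cite{ZZN26}. This leads to two questions.
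\begin{itemize}
\item Does Raz's \emph{space bound} hold for qubits? Liu, Raz and Zhan \cite{LRZ23} proved that a learner needs $\Omega(n^2)$ classical bits, or $\Omega(n)$ qubits, or $2^{\Omega(n)}$ samples. Their theorem leaves open whether $O(n)$ qubits suffice for learning from subexponentially many samples.
\item Is the \emph{encryption scheme} that Raz derived from his theorem secure against quantum storage? Its honest users need $O(n)$ bits, and a classical attacker needs $\Omega(n^2)$. The number of qubits it was known to withstand is only linear in $n$, that is, of the same order as the key length.
\end{itemize}

\subsection{Our Contributions}

We answer both questions affirmatively. Our learners may apply an arbitrary quantum channel after each sample. The only restriction is on the total number of qubits and bits kept between samples (Definition~\ref{def:learner}).

\paragraph{Space.} The main result is the quantum form of Raz's theorem.

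\begin{theorem*}[Learning; see Theorem~\ref{thm:learn}]
Let $\gamma\in(0,1/8)$ and $n\ge 16/\gamma$. A learner with at most $(1/8-\gamma)n^2$ qubits and at most $2^{\gamma n/2}$ samples outputs $x$ with probability at most $2\cdot 2^{-\gamma n}$.
\end{theorem*}

The space $\F^n$ has $2^{n^2/4+O(n)}$ affine subspaces. A classical learner that stores the current solution set therefore succeeds with $n^2/4+O(n)$ bits and $O(n)$ samples. So, with $2^{o(n)}$ samples, quantum memory saves at most a factor of $2+o(1)$ over Gaussian elimination. For comparison, the classical theorem in \cite{Raz16} covers memory $cn^2$ for $c<1/20$. Our theorem also applies to parity with noise, because a learner can add the noise itself.

\paragraph{Simulation.} The same argument describes everything that the learner knows about $x$.

\begin{theorem*}[Simulation; see Theorem~\ref{thm:sim}]
Let $n\ge100$, and let a learner have $m\le n^2/20$ qubits and at most $2^{n/20}$ samples. The joint state of $x$ and the final memory is within $2\cdot2^{-n/20}$, in trace norm, of a state of the following form. Draw an affine subspace $w$ of codimension at most $\lceil 2m/n\rceil$, draw $x$ uniformly from $w$, and prepare the memory in a state that depends only on $w$.
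\end{theorem*}

Storing samples verbatim already gives $\lfloor m/(n+1)\rfloor$ equations. Superpositions and exponentially many further samples can thus do no more than about double this number.

\paragraph{Security.} The lower bound holds for the easier task of telling the stream from a random one.

\begin{theorem*}[Distinguishing; see Theorem~\ref{thm:dist}]
With the parameters of the first theorem, a learner distinguishes the samples $(a,\ip{a}{x})$ from uniformly random pairs with advantage at most $2\cdot2^{-\gamma n/2}$.
\end{theorem*}

It follows that Raz's scheme, with an $n$-bit key, can be used $2^{\gamma n/2}$ times against an attacker with $(1/8-\gamma)n^2$ qubits who chooses the plaintexts adaptively (Corollary~\ref{cor:enc}).

We do not determine the optimal constant between $1/8$ and $1/4$. The proof is for a single pass. It uses the linear structure of the problem, so it does not cover the general extractor matrices treated in \cite{GRT18,LRZ23}.

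\subsection{Related work}

\paragraph{Learning with classical memory.} Raz's theorem confirmed a conjecture of \cite{SVW16}. It has been extended to sparse parities \cite{KRT17}, to broad classes of learning problems \cite{Raz17,GRT18,BOY18}, to noisy samples \cite{GKLR21}, to distinguishing problems \cite{GKR20}, and to a constant number of passes \cite{GRT19,LTWY23}. The first proof \cite{Raz16} labels the states of the learner with affine subspaces. Most later proofs instead follow the posterior distribution of $x$, and stop the computation when it becomes too concentrated. We return to affine subspaces. In particular, Lemma~\ref{lem:reach} is Raz's bound on the probability of reaching a fixed subspace, which we reprove with our parameters.

\paragraph{Learning with quantum memory.} The closest earlier result is that of \cite{LRZ23}, stated above. It adapts the method of posteriors to a memory with a large classical part and a small quantum part. For parity, we raise the number of qubits from $cn$ to $cn^2$ and keep the exponential bound on samples. A separate line of work lets the \emph{samples} be quantum states, and limits the quantum memory but not the classical memory \cite{CCHL21,AS26}. In our problem, unlimited classical memory would make learning easy.

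\paragraph{Two-party testing.} Andoni, Malkin and Shekel Nosatzki \cite{AMN18} study two players who hold i.i.d.\ samples and wish to test their distributions with little communication. Their protocols, which build on the flattening method of \cite{DK16}, loosely resemble our proof in outline. We explain the connection below; we use none of their theorems.

\paragraph{Bounded-storage cryptography.} Security from a bound on the attacker's storage goes back to Maurer \cite{Mau92}. The bounded-quantum-storage model of \cite{DFSS05} uses quantum communication and leaves the attacker's classical storage unbounded. Here, as in \cite{Raz16,LRZ23}, the honest parties and their messages are classical, and all of the attacker's storage is counted.

\subsection{Our Techniques}

Cut the stream at some time. Alice holds the samples before the cut, Bob holds those after it, and the memory is an $m$-qubit message from Alice to Bob.

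\paragraph{A short list and a crude $\ell_2$ estimate.} The closeness tester of \cite{AMN18} has two parts. A short list of samples is transmitted exactly, and everything else is handled by an $\ell_2$ estimate. The saving comes from the observation that additional samples allow this estimate to be much cruder. Our proof makes a similar division in order to \emph{simulate} a message. We replace Alice's knowledge by fewer than $d$ explicit equations, and bound the loss in $\ell_2$. Our estimate is very crude: it passes from the operator norm to the Frobenius norm, which costs the full dimension $2^m$. The samples pay for this. Each of the $d$ equations contributes a factor of $2^{-\Omega(n)}$, and $d=\Theta(n)$ of them outweigh $2^m$.

\paragraph{Working backwards.} Posterior-based proofs stop the learner on an event that involves both $x$ and the memory. With quantum memory this requires a measurement that depends on $x$, and the disturbance it causes can itself reveal $x$. We avoid such measurements by looking at Bob. For each $x$, his chance of success is described by a Hermitian matrix $B(x)$. If Alice knows only that $x$ is uniform in an affine subspace $w$, her best message is a top eigenvector of the average $B(w)$ of $B(x)$ over $w$. We follow this top eigenvalue along the stream. A new sample adds an equation to Alice's list, and whenever the list reaches length $d$ we shorten it in the way that costs least.

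\paragraph{Counting critical subspaces.} Shortening the list is costly only if the top eigenvalue on $w$ exceeds, by some $\eta$, the top eigenvalue on every larger subspace. We call such a $w$ \emph{critical}. If the matrices are diagonal, one can count critical subspaces by a union bound over the $2^m$ memory states. In general the eigenvector ranges over a sphere, whose nets have size doubly exponential in $m$.

Instead, we use the gap $\eta$ to solve the eigenvector equation with the resolvent of a larger subspace. We substitute the solution into itself $d$ times, moving to a smaller subspace each time. This writes the eigenvector as a sum over chains of subspaces, and every step of a chain contributes a new Fourier coefficient of $B$. Parseval's identity then bounds the total weight of all chains, and the dimension enters only once. The expansion resembles the self-avoiding expansions of perturbation theory \cite{Fee48,And58}. Fourier analysis of matrix-valued functions has been applied to quantum messages before, for example in \cite{BRW08}.

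\section{Preliminaries}

\paragraph{Notation.} For a Hermitian matrix $A$, we write $\lambda(A)$ for its largest eigenvalue, and $A\preceq A'$ means that $A'-A$ is positive semidefinite. The operator, Frobenius and trace norms are $\|\cdot\|$, $\fro{\cdot}$ and $\|\cdot\|_1$. Logarithms are to base $2$. Unless a distribution is specified, expectations are over uniform choices.

\paragraph{Flats.} A \emph{flat} is a nonempty affine subspace of $\F^n$. For a flat $w$, let
\[
w^\perp=\{a\in\F^n:\ \ip{a}{\cdot}\text{ is constant on }w\}.
\]
This is a linear subspace of dimension $\codim w$, and $w\subseteq v$ implies $v^\perp\subseteq w^\perp$. A \emph{half} of a flat $v$ is a flat $v'\subset v$ with $\codim v'=\codim v+1$.

\paragraph{Learners and tests.} A channel is a completely positive, trace-preserving map. Its adjoint $\Phi^*$ is positive and maps $I$ to $I$. Hence, for Hermitian $A$,
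\begin{equation}\label{eq:adjoint}
\Phi^*(A)\preceq\lambda(A)\,I\qquad\text{and}\qquad\|\Phi^*(A)\|\le\|A\|.
\end{equation}

\begin{definition}\label{def:learner}
A \emph{learner with $m$ qubits and $t$ samples} consists of a state $\rho_0$ on $\mathbb C^{2^m}$ and a channel $\Phi_{j,a,b}$ on this space for every $j\in\{1,\dots,t\}$, $a\in\F^n$ and $b\in\F$. If the $j$-th sample is $(a,b)$, the learner applies $\Phi_{j,a,b}$. Its state after $j$ samples, when the secret is $x$, is
\[
\rho_j(x)=\E_a\,\Phi_{j,a,\ip{a}{x}}\big(\rho_{j-1}(x)\big),\qquad \rho_0(x)=\rho_0 .
\]
The output is obtained by an arbitrary measurement of the final state.
\end{definition}

Within one step, the learner may use any amount of workspace, randomness and computation. Classical bits kept between steps count towards $m$.

\begin{definition}
A \emph{test of dimension $D$} is a function $B$ from $\F^n$ to Hermitian $D\times D$ matrices with $\|B(x)\|\le1$ for all $x$. For a flat $w$, we write $B(w)=\E_{x\in w}B(x)$.
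\end{definition}

\section{Quantum Messages: Counting Critical Flats}\label{sec:count}

This section concerns a single test and does not involve the stream. It contains the part of the proof that deals with superpositions.

\begin{definition}
Let $\eta>0$. A flat $w$ is \emph{$\eta$-critical} for a test $B$ if
\[
\lambda(B(w))\ge\lambda(B(v))+\eta\qquad\text{for every flat }v\supsetneq w .
\]
\end{definition}

\begin{theorem}[Critical flats]\label{thm:count}
Let $B$ be a test of dimension $D$, let $1\le d\le n$, and let $\eta>0$. The number of $\eta$-critical flats of codimension $d$ is at most
\[
D\cdot2^{d(d+3)/2}\cdot\eta^{-2d}.
\]
\end{theorem}

The important features are that the bound is independent of $n$ and linear in $D$. A bound with $D^d$ in place of $D$ would give only a linear lower bound on memory.

\subsection{Tool: differences between a flat and its halves}

For a half $v'$ of $v$, put $\Delta(v,v')=B(v')-B(v)$. This matrix is Hermitian.

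\begin{lemma}\label{lem:fourier}
Let $v$ be a flat.
\begin{enumerate}
\item[(i)] If $w\subsetneq v$ is a flat and $r=\codim w-\codim v$, then exactly $2^r-1$ halves of $v$ contain $w$, and
\[
B(w)-B(v)=\sum_{v'\text{ half of }v,\ v'\supseteq w}\Delta(v,v').
\]
\item[(ii)] $\displaystyle\sum_{v'\text{ half of }v}\Delta(v,v')^2\preceq2I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $v$ with $\F^k$ by an affine bijection. Put $\chi_c(y)=(-1)^{\ip{c}{y}}$ and $\widehat B(c)=\E_{y\in\F^k}\chi_c(y)B(y)$, so that $\widehat B(0)=B(v)$. The halves of $v$ are the sets $\{y:\chi_c(y)=\sigma\}$ with $c\ne0$ and $\sigma\in\{-1,1\}$. Such a half $v'$ has density $1+\sigma\chi_c$ with respect to the uniform distribution on $v$. Hence $\Delta(v,v')=\sigma\widehat B(c)$.

For (i), let $S\subseteq\F^k$ be the $r$-dimensional space of those $c$ for which $\chi_c$ is constant on $w$, and let $\sigma_c$ be this constant. The halves containing $w$ are the sets $\{\chi_c=\sigma_c\}$ with $c\in S\setminus\{0\}$. The density of $w$ in $v$ is $\sum_{c\in S}\sigma_c\chi_c$. Therefore $B(w)=\widehat B(0)+\sum_{c\in S\setminus\{0\}}\sigma_c\widehat B(c)$.

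For (ii), orthogonality of the characters gives $\sum_c\widehat B(c)^2=\E_yB(y)^2\preceq I$. Every term is positive semidefinite, and each $c\ne0$ corresponds to two halves.
\end{proof}

\subsection{Expansion along chains}

A \emph{chain} is a sequence $f=(v_0,v_1,\dots,v_d)$ in which $v_0=\F^n$ and each $v_i$ is a half of $v_{i-1}$. We write $f\to w$ if $v_d=w$. By Lemma~\ref{lem:fourier}(i), the number of chains ending at a given flat of codimension $d$ is
\[
N=\prod_{r=1}^d(2^r-1)\le2^{d(d+1)/2}.
\]
For a flat $v$ and a real number $s\ge0$, let
\[
C_s(v)=\exp\big(-s\,(\lambda(B(v))\,I-B(v))\big),\qquad\text{so that}\quad 0\preceq C_s(v)\preceq I .
\]
For a chain $f$ and a vector $\mathbf s=(s_0,\dots,s_{d-1})\in[0,\infty)^d$, define
\[
P_{\mathbf s}(f)=C_{s_0}(v_0)\Delta(v_0,v_1)\;C_{s_1}(v_1)\Delta(v_1,v_2)\;\cdots\;C_{s_{d-1}}(v_{d-1})\Delta(v_{d-1},v_d).
\]
The \emph{weight} of $f$ is $\E_{\mathbf s}\fro{P_{\mathbf s}(f)}^2$, where the $s_i$ are independent with density $\eta e^{-\eta s}$. We show that the total weight is small, and that every critical flat takes a definite share of it.

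\begin{lemma}\label{lem:total}
The total weight of all chains is at most $2^dD$.
\end{lemma}

\begin{proof}
For any $D\times D$ matrix $P$, any flat $v$ and any $s\ge0$, Lemma~\ref{lem:fourier}(ii) gives
\[
\sum_{v'\text{ half of }v}\fro{P\,C_s(v)\Delta(v,v')}^2
=\tr\Big(P\,C_s(v)\Big(\sum_{v'}\Delta(v,v')^2\Big)C_s(v)P^*\Big)
\le2\fro{P\,C_s(v)}^2\le2\fro{P}^2 .
\]
Fix $\mathbf s$, and use this inequality to sum over $v_d$, then over $v_{d-1}$, and so on down to $v_1$. We get $\sum_f\fro{P_{\mathbf s}(f)}^2\le2^d\fro{I}^2=2^dD$. Now average over $\mathbf s$.
\end{proof}

\begin{lemma}\label{lem:share}
If $w$ is $\eta$-critical and has codimension $d$, then the chains ending at $w$ have total weight at least $\eta^{2d}/N$.
\end{lemma}

\begin{proof}
Let $\mu=\lambda(B(w))$, and let $\psi$ be a unit vector with $B(w)\psi=\mu\psi$. Consider a flat $v\supsetneq w$. Its gap $g(v)=\mu-\lambda(B(v))$ is at least $\eta$. So $\mu I-B(v)$ is positive definite, and its inverse is
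\begin{equation}\label{eq:resolvent}
R(v)=\int_0^\infty e^{-s(\mu I-B(v))}\,ds=\int_0^\infty e^{-s\,g(v)}\,C_s(v)\,ds .
\end{equation}
We have $(\mu I-B(v))\psi=(B(w)-B(v))\psi$. By Lemma~\ref{lem:fourier}(i), it follows that
\begin{equation}\label{eq:step}
\psi=\sum_{v'\text{ half of }v,\ v'\supseteq w}R(v)\,\Delta(v,v')\,\psi .
\end{equation}

Start from \eqref{eq:step} with $v=v_0=\F^n$. In the term indexed by $v'=v_1$, replace the final $\psi$ using \eqref{eq:step} with $v=v_1$, and continue in this way. Each $v_i$ with $i<d$ strictly contains $w$, so all of these substitutions are valid, and $v_d=w$. The result is the exact identity
\[
\psi=\sum_{f\to w}R(v_0)\Delta(v_0,v_1)\,R(v_1)\Delta(v_1,v_2)\cdots R(v_{d-1})\Delta(v_{d-1},v_d)\,\psi .
\]
Insert \eqref{eq:resolvent} and take Euclidean norms. Since $g(v_i)\ge\eta$ and $\|P\psi\|\le\fro{P}$,
\[
1\le\sum_{f\to w}\int_{[0,\infty)^d}e^{-\eta(s_0+\dots+s_{d-1})}\fro{P_{\mathbf s}(f)}\,d\mathbf s
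=\eta^{-d}\sum_{f\to w}\E_{\mathbf s}\fro{P_{\mathbf s}(f)} .
\]
The sum has $N$ terms. By the Cauchy--Schwarz inequality, $\eta^{2d}\le N\sum_{f\to w}\E_{\mathbf s}\fro{P_{\mathbf s}(f)}^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Every chain ends at exactly one flat. By Lemmas~\ref{lem:total} and~\ref{lem:share}, the number of critical flats of codimension $d$ is at most $2^dD\cdot N\eta^{-2d}\le D\,2^{d(d+3)/2}\eta^{-2d}$.
\end{proof}

\begin{remark}
The term $d^2/2$ in the exponent is needed even for $D=1$. Let $n\ge2d$ and $B(x)=(-1)^{x_1x_{d+1}+\dots+x_dx_{2d}}$. For each symmetric $d\times d$ matrix $M$ over $\F$ with zero diagonal, $B$ equals $1$ on the flat $(x_{d+1},\dots,x_{2d})=(x_1,\dots,x_d)M$. On any flat of codimension less than $d$, the quadratic form has rank at least $2$, so the average of $B$ is at most $1/2$. This gives $2^{d(d-1)/2}$ flats that are $\frac12$-critical.
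\end{remark}

\section{Parity Learning: Space Lower Bound}\label{sec:learn}

We now apply Theorem~\ref{thm:count} at every position of the stream.

\begin{theorem}[Learning]\label{thm:learn}
Let $\gamma\in(0,1/8)$ and $n\ge16/\gamma$. A learner with $m\le(1/8-\gamma)n^2$ qubits and $t\le2^{\gamma n/2}$ samples outputs a uniformly random secret $x$ with probability at most $2\cdot2^{-\gamma n}$.
\end{theorem}

This is a special case of the following statement. It says that no test can be passed much better than by someone who knows fewer than $d$ equations about $x$.

\begin{theorem}[General tests]\label{thm:general}
Let $1\le d\le n$ and $\eta>0$. For every learner with $m$ qubits and $t$ samples, and every test $B$ of dimension $2^m$,
\[
\E_x\tr\big(B(x)\rho_t(x)\big)\le\max_{\codim w<d}\lambda(B(w))+\delta,
\]
where the maximum is over flats and
\begin{equation}\label{eq:delta}
\delta=t\eta+2t\cdot2^m\big(2^{2d+1-n}\,t\,\eta^{-2}\big)^d .
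\end{equation}
\end{theorem}

\subsection{The list of equations}

Pull the test back through the learner by setting
\[
B_t=B,\qquad B_{j-1}(x)=\E_a\,\Phi^*_{j,a,\ip{a}{x}}\big(B_j(x)\big).
\]
By \eqref{eq:adjoint}, each $B_j$ is a test. The quantity $\tr(B_j(x)\rho_j(x))$ is the same for all $j$. Since $\rho_0$ does not depend on $x$,
\begin{equation}\label{eq:start}
\E_x\tr\big(B(x)\rho_t(x)\big)=\tr\big(B_0(\F^n)\rho_0\big)\le\lambda\big(B_0(\F^n)\big).
\end{equation}
We abbreviate $\lambda_j(w)=\lambda(B_j(w))\in[-1,1]$.

The following classical random process represents Alice's list by its solution set. It is used only in the analysis. Observe that it has no fixed secret: each new equation is answered according to a fresh point of the current flat.

\medskip
\noindent\fbox{\parbox{0.96\textwidth}{
\textbf{The list process}

Set $W_0=\F^n$. For $j=1,\dots,t$:
\begin{enumerate}
\item Draw $a_j\in\F^n$ and $y_j\in W_{j-1}$ uniformly and independently. Set $b_j=\ip{a_j}{y_j}$.
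\item Add the equation: let $U_j=\{x\in W_{j-1}:\ip{a_j}{x}=b_j\}$.
\item If $\codim U_j<d$, set $W_j=U_j$. Otherwise, let $W_j$ be a flat $v\supsetneq U_j$ that maximizes $\lambda_j(v)$, with ties broken in a fixed way.
\end{enumerate}
}}
\medskip

By induction, $\codim W_j<d$ and $\codim U_j\le d$ for all $j$. Moreover,
\begin{equation}\label{eq:perp}
W_j^\perp\subseteq U_j^\perp=W_{j-1}^\perp+\operatorname{span}(a_j).
\end{equation}

\subsection{Analysis of the process}

Adding an equation does not lower the top eigenvalue on average.

\begin{lemma}\label{lem:add}
For every $j\ge1$, $\ \lambda_{j-1}(W_{j-1})\le\E\big[\lambda_j(U_j)\mid W_{j-1}\big]$.
\end{lemma}

\begin{proof}
Fix $W_{j-1}=w$. Given $(a_j,b_j)$, the point $y_j$ is uniform in $U_j$. By linearity and \eqref{eq:adjoint},
\[
B_{j-1}(w)=\E_{a_j,y_j}\,\Phi^*_{j,a_j,b_j}\big(B_j(y_j)\big)
=\E_{a_j,b_j}\,\Phi^*_{j,a_j,b_j}\big(B_j(U_j)\big)
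\preceq\E_{a_j,b_j}\big[\lambda_j(U_j)\big]\,I .\qedhere
\]
\end{proof}

Next, the process is very unlikely to visit any one flat of codimension $d$, however the list is shortened. The argument is from \cite{Raz16}.

\begin{lemma}\label{lem:reach}
For every flat $u$ of codimension $d$ and every $j\le t$,
\[
\Pr[U_j=u]\le t^d\cdot2^{d(3d-1)/2-nd}.
\]
\end{lemma}

\begin{proof}
Put $\phi(w)=\dim(w^\perp\cap u^\perp)$. Then $\phi(W_0)=0$, and \eqref{eq:perp} gives
\[
\phi(W_k)\le\phi(U_k)\le\phi(W_{k-1})+1\qquad\text{for all }k\ge1 .
\]
Call step $k$ an \emph{$i$-rise} if $\phi(W_{k-1})=i$ and $\phi(U_k)=i+1$. In an $i$-rise, $u^\perp$ contains a vector of $U_k^\perp\setminus W_{k-1}^\perp$. That vector has the form $a_k+c$ with $c\in W_{k-1}^\perp$, so $a_k\in W_{k-1}^\perp+u^\perp$. This subspace has dimension at most $(d-1)+d-i$, and $a_k$ is uniform and independent of the earlier steps. Hence, given any history, step $k$ is an $i$-rise with probability at most $2^{2d-1-i-n}$.

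If $U_j=u$, then $\phi(U_j)=d$. For $i=0,\dots,d-1$, let $k_i$ be the first step $k$ with $\phi(U_k)\ge i+1$. By the displayed inequalities, step $k_i$ is an $i$-rise, and $k_0<\dots<k_{d-1}$. A union bound over the at most $t^d$ choices of these steps gives
\[
\Pr[U_j=u]\le t^d\prod_{i=0}^{d-1}2^{2d-1-i-n}=t^d\cdot2^{d(3d-1)/2-nd}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $\mathcal K_j$ be the set of flats of codimension $d$ that are $\eta$-critical for $B_j$. This set is determined by the learner and the test, and does not depend on the random choices of the process. Theorem~\ref{thm:count} and Lemma~\ref{lem:reach} give
\[
\Pr[U_j\in\mathcal K_j]\le2^m\,2^{d(d+3)/2}\,\eta^{-2d}\cdot t^d\,2^{d(3d-1)/2-nd}
=2^m\big(2^{2d+1-n}\,t\,\eta^{-2}\big)^d .
\]
Call the right-hand side $\beta$, so that $\delta=t(\eta+2\beta)$.

Consider item 3 of the process. If $\codim U_j<d$, the eigenvalue does not change. If $\codim U_j=d$ and $U_j\notin\mathcal K_j$, some flat $v\supsetneq U_j$ has $\lambda_j(v)>\lambda_j(U_j)-\eta$, so the eigenvalue drops by less than $\eta$. In the remaining case it drops by at most $2$. Together with Lemma~\ref{lem:add}, this yields
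\[
\E\,\lambda_{j-1}(W_{j-1})\le\E\,\lambda_j(U_j)\le\E\,\lambda_j(W_j)+\eta+2\beta .
\]
Summing over $j$, we obtain $\lambda_0(\F^n)\le\E\,\lambda(B(W_t))+\delta$. Since $\codim W_t<d$, the theorem follows from \eqref{eq:start}.
\end{proof}

It remains to choose the parameters.

\begin{claim}\label{cl:param}
Let $\gamma,n,m,t$ be as in Theorem~\ref{thm:learn}, and set $d=\lfloor n/4\rfloor$ and $\eta=2^{-3\gamma n/2}$. Then $2^{d-n}+\delta\le2\cdot2^{-\gamma n}$.
\end{claim}

\begin{proof}
We may assume $t\ge1$, since $\delta$ increases with $t$. The first term of \eqref{eq:delta} is at most $2^{-\gamma n}$. For the second, note that
\[
2d^2-nd=2(d-n/4)^2-n^2/8\le2-n^2/8\qquad\text{and}\qquad\log(t\eta^{-2})\le7\gamma n/2 .
\]
So the logarithm of the second term is at most
\[
1+\frac{\gamma n}2+\Big(\frac18-\gamma\Big)n^2+\Big(2-\frac{n^2}8+\frac n4\Big)+\frac{7\gamma n^2}8
=3+\frac{\gamma n}2+\frac n4-\frac{\gamma n^2}8 .
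\]
This is at most $-n$, because $\gamma n\ge16$ and $n>128$. Finally, $2^{d-n}+2^{-n}\le2^{-3n/4}+2^{-n}\le2^{-\gamma n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
Let $B(x)$ be the element of the final measurement that corresponds to the output $x$. Then $B(x)\succeq0$ and $\sum_xB(x)\preceq I$, and the success probability is $\E_x\tr(B(x)\rho_t(x))$. Take $d$ and $\eta$ as in Claim~\ref{cl:param}. Every flat $w$ of codimension less than $d$ satisfies $B(w)\preceq I/|w|\preceq2^{d-n}I$. By Theorem~\ref{thm:general}, the success probability is at most $2^{d-n}+\delta\le2\cdot2^{-\gamma n}$.
\end{proof}

\section{Parity Learning: Simulation by Linear Equations}\label{sec:sim}

Theorem~\ref{thm:general} holds for every test, so by duality it describes the learner's state. For a flat $w$, let $\pi_w=\E_{x\in w}\proj{x}$. The joint state of the secret and the final memory is
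\[
\omega=\E_x\,\proj{x}\otimes\rho_t(x).
\]

\begin{theorem}[Simulation]\label{thm:sim}
Let $n\ge100$, and consider a learner with $m\le n^2/20$ qubits and $t\le2^{n/20}$ samples. There are a distribution $p$ on flats of codimension at most $\lceil2m/n\rceil$ and $m$-qubit states $\sigma_w$ such that
\[
\Big\|\,\omega-\sum_wp(w)\,\pi_w\otimes\sigma_w\Big\|_1\le2\cdot2^{-n/20}.
\]
\end{theorem}

\begin{proof}
Set $d=\lceil2m/n\rceil+1$ and $\eta=2^{-n/10}$. Then $2d+1\le n/5+5\le n/4$ and $t\eta^{-2}\le2^{n/4}$. Hence
\[
\big(2^{2d+1-n}t\eta^{-2}\big)^d\le2^{-nd/2}\le2^{-m-n/2},
\]
and \eqref{eq:delta} gives $\delta\le2^{-n/20}+2\cdot2^{n/20-n/2}\le2\cdot2^{-n/20}$.

Let $\mathcal C$ be the convex hull of the states $\pi_w\otimes\sigma$ with $\codim w<d$. It is compact, and each of its elements has the form required by the theorem. For a test $B$, put $\widetilde B=\sum_x\proj{x}\otimes B(x)$. For $\tau\in\mathcal C$, the operator $\omega-\tau$ is Hermitian and block diagonal in $x$, so $\|\omega-\tau\|_1=\max_B\tr(\widetilde B(\omega-\tau))$. Also,
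\[
\max_{\tau\in\mathcal C}\tr(\widetilde B\tau)=\max_{\codim w<d}\lambda(B(w)).
\]
The tests form a compact convex set. The minimax theorem and Theorem~\ref{thm:general} therefore give
\[
\min_{\tau\in\mathcal C}\|\omega-\tau\|_1
=\max_B\Big(\E_x\tr\big(B(x)\rho_t(x)\big)-\max_{\codim w<d}\lambda(B(w))\Big)\le\delta .\qedhere
\]
\end{proof}

\section{Parity Learning: Pseudorandomness and Security}\label{sec:security}

In this section the learner's final measurement either accepts or rejects. In the \emph{real} experiment, $x$ is uniform and the samples are $(a_j,\ip{a_j}{x})$. In the \emph{random} experiment, the samples are independent and uniform in $\F^n\times\F$. The learner's \emph{advantage} is the absolute difference between its two acceptance probabilities.

\begin{theorem}[Distinguishing]\label{thm:dist}
Let $\gamma\in(0,1/8)$ and $n\ge16/\gamma$. A learner with $m\le(1/8-\gamma)n^2$ qubits and $t\le2^{\gamma n/2}$ samples has advantage at most $2\cdot2^{-\gamma n/2}$.
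\end{theorem}

The proof is the standard hybrid argument, as used for classical memory in \cite{Raz16,GKR20}.

\begin{proof}
Let $p_j$ be the acceptance probability when the first $j$ samples are real and the others are random. Fix $j\ge1$. Let $\Pi$ be the accepting operator pulled back through the random steps $j+1,\dots,t$. It does not depend on $x$, and $0\preceq\Pi\preceq I$. Put $\Pi_{a,b}=\Phi^*_{j,a,b}(\Pi)$. Then
\[
p_j-p_{j-1}=\E_x\tr\big(B(x)\rho_{j-1}(x)\big),\qquad\text{where}\quad
B(x)=\E_a\,(-1)^{\ip{a}{x}}\,\frac{\Pi_{a,0}-\Pi_{a,1}}2 .
\]
Both $B$ and $-B$ are tests. Take $d$ and $\eta$ as in Claim~\ref{cl:param}. The average of $(-1)^{\ip{a}{x}}$ over $x\in w$ vanishes unless $a\in w^\perp$. Hence $\|B(w)\|\le2^{d-n}$ whenever $\codim w<d$. Apply Theorem~\ref{thm:general} to the first $j-1$ steps of the learner, once with $B$ and once with $-B$. By Claim~\ref{cl:param}, we get $|p_j-p_{j-1}|\le2\cdot2^{-\gamma n}$. Summing over $j$ proves the theorem.
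\end{proof}

Raz's scheme \cite{Raz16} has a uniform key $x\in\F^n$. It encrypts a bit $z$ as $(a,\ip{a}{x}+z)$, with a fresh uniform $a$. Consider the following attack, in which a hidden bit $h$ is fixed. In each of $t$ rounds, the attacker operates on its memory to choose two bits $z_0,z_1$, receives an encryption of $z_h$, and updates its memory. It keeps at most $m$ qubits between rounds, and at the end it accepts or rejects.

\begin{corollary}[Encryption]\label{cor:enc}
With the parameters of Theorem~\ref{thm:dist}, the attacker's acceptance probabilities for $h=0$ and $h=1$ differ by at most $4\cdot2^{-\gamma n/2}$.
\end{corollary}

\begin{proof}
For each $h$, define a learner as follows. On the sample $(a,b)$, it runs one round of the attacker and supplies the ciphertext $(a,b+z_h)$. This is a channel on $m$ qubits that depends only on the round and on $(a,b)$. In the real experiment, this learner reproduces the attack with hidden bit $h$. In the random experiment, the ciphertext is uniform and independent of $(z_0,z_1)$ and of the attacker's state, so the two learners accept with the same probability. Apply Theorem~\ref{thm:dist} to each of them.
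\end{proof}

\begin{thebibliography}{GKKRW07}

\bibitem[AMN18]{AMN18} A.~Andoni, T.~Malkin, and N.~Shekel Nosatzki. Two party distribution testing: Communication and security. arXiv:1811.04065, 2018.

\bibitem[And58]{And58} P.~W. Anderson. Absence of diffusion in certain random lattices. \emph{Physical Review}, 109, 1958.

\bibitem[AS26]{AS26} S.~Arunachalam and L.~Schatzki. Optimal stabilizer testing and learning with limited quantum memory. arXiv:2607.02444, 2026.

\bibitem[BOY18]{BOY18} P.~Beame, S.~Oveis Gharan, and X.~Yang. Time-space tradeoffs for learning finite functions from random evaluations, with applications to polynomials. In \emph{COLT}, 2018.

\bibitem[BRW08]{BRW08} A.~Ben-Aroya, O.~Regev, and R.~de Wolf. A hypercontractive inequality for matrix-valued functions with applications to quantum computing and LDCs. In \emph{FOCS}, 2008.

\bibitem[CCHL21]{CCHL21} S.~Chen, J.~Cotler, H.-Y. Huang, and J.~Li. Exponential separations between learning with and without quantum memory. In \emph{FOCS}, 2021.

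\bibitem[DFSS05]{DFSS05} I.~Damg{\aa}rd, S.~Fehr, L.~Salvail, and C.~Schaffner. Cryptography in the bounded quantum-storage model. In \emph{FOCS}, 2005.

\bibitem[DK16]{DK16} I.~Diakonikolas and D.~M. Kane. A new approach for testing properties of discrete distributions. In \emph{FOCS}, 2016.

\bibitem[Fee48]{Fee48} E.~Feenberg. A note on perturbation theory. \emph{Physical Review}, 74, 1948.

\bibitem[GKKRW07]{GKKRW07} D.~Gavinsky, J.~Kempe, I.~Kerenidis, R.~Raz, and R.~de Wolf. Exponential separations for one-way quantum communication complexity, with applications to cryptography. In \emph{STOC}, 2007.

\bibitem[GKLR21]{GKLR21} S.~Garg, P.~K. Kothari, P.~Liu, and R.~Raz. Memory-sample lower bounds for learning parity with noise. In \emph{RANDOM}, 2021. arXiv:2107.02320.

\bibitem[GKR20]{GKR20} S.~Garg, P.~K. Kothari, and R.~Raz. Time-space tradeoffs for distinguishing distributions and applications to security of Goldreich's PRG. In \emph{RANDOM}, 2020.

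\bibitem[GRT18]{GRT18} S.~Garg, R.~Raz, and A.~Tal. Extractor-based time-space lower bounds for learning. In \emph{STOC}, 2018. arXiv:1708.02639.

\bibitem[GRT19]{GRT19} S.~Garg, R.~Raz, and A.~Tal. Time-space lower bounds for two-pass learning. In \emph{CCC}, 2019.

\bibitem[KRT17]{KRT17} G.~Kol, R.~Raz, and A.~Tal. Time-space hardness of learning sparse parities. In \emph{STOC}, 2017.

\bibitem[LeG06]{LeG06} F.~Le Gall. Exponential separation of quantum and classical online space complexity. In \emph{SPAA}, 2006.

\bibitem[LRZ23]{LRZ23} Q.~Liu, R.~Raz, and W.~Zhan. Memory-sample lower bounds for learning with classical-quantum hybrid memory. In \emph{STOC}, 2023.

\bibitem[LTWY23]{LTWY23} X.~Lyu, A.~Tal, H.~Wu, and J.~Yang. Tight time-space lower bounds for constant-pass learning. In \emph{FOCS}, 2023. arXiv:2310.08070.

\bibitem[Mau92]{Mau92} U.~Maurer. Conditionally-perfect secrecy and a provably-secure randomized cipher. \emph{Journal of Cryptology}, 5, 1992.

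\bibitem[Raz16]{Raz16} R.~Raz. Fast learning requires good memory: A time-space lower bound for parity learning. In \emph{FOCS}, 2016. arXiv:1602.05161.

\bibitem[Raz17]{Raz17} R.~Raz. A time-space lower bound for a large class of learning problems. In \emph{FOCS}, 2017.

\bibitem[Sha14]{Sha14} O.~Shamir. Fundamental limits of online and distributed algorithms for statistical learning and estimation. In \emph{NIPS}, 2014.

\bibitem[SVW16]{SVW16} J.~Steinhardt, G.~Valiant, and S.~Wager. Memory, communication, and statistical queries. In \emph{COLT}, 2016.

\bibitem[ZZN+26]{ZZN26} H.~Zhao, A.~Zlokapa, H.~Neven, R.~Babbush, J.~Preskill, J.~R. McClean, and H.-Y. Huang. Exponential quantum advantage in processing massive classical data. arXiv:2604.07639, 2026.

\end{thebibliography}

\end{document}
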